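\documentclass[12pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[First-order transition for semiflexible polymers]
{A First-Order Ordering Transition for Semiflexible Polymers on the Cubic Lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the grand canonical version of Flory's model of semiflexible polymers
on $\Z^3$: self-avoiding and mutually avoiding chains, rings allowed, with a
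weight $b$ for each bend and no attraction. Flory predicted in 1956 that
stiffness and excluded volume alone produce a first-order transition to an
orientationally ordered phase. We prove this prediction for the present model,
for all sufficiently small $b$. At a chemical potential of order $b^2$ the
density jumps from at most $6\sqrt b$ to at least $3/5$, and from that point on
the cubic symmetry is spontaneously broken. The proof compares two entropies of
order $b^2$, one bounded from below by a stochastic construction and the other
from above by a transfer matrix, and localizes the comparison through
chessboard estimates.

\par\bigskip\noindent
{\it MSC 2020:} primary: 82B26, 82D60; secondary: 82B20, 60K35.
\par\smallskip\noindent
{\it Keywords:} semiflexible polymers, Flory model, first-order phase
transition, orientational order, reflection positivity, large deviations.
\end{abstract}

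\maketitle

\section{Introduction}

This paper is concerned with the phase diagram of \emph{semiflexible lattice
polymers}. In the model introduced by Flory \cite{Fl}, a polymer is a
self-avoiding path, different polymers may not share a site, and each bend
costs a fixed energy. There is no other interaction. On the basis of a
mean-field count, Flory predicted that sufficiently stiff chains cannot remain
disordered at high density, and that they order through a first-order
transition. This has become a standard explanation for the ordering of polymer
solutions and melts.

The prediction has been disputed for a long time (see \cite{JK} for the
history). Nagle \cite{Na} observed that, if rings are allowed, the fully packed
model on the square lattice is the $F$-model, whose transition is of infinite
order \cite{Li}. Gujrati and Goldstein \cite{GG} proved that Flory's formula
for the entropy is incorrect for stiff chains. For a single chain filling the
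square lattice, the field theory of Jacobsen and Kondev \cite{JK} predicts a
continuous transition, while simulations with vacancies indicate a first-order
one \cite{BY,AR}. Later mean-field and Bethe approximations give a first-order
transition \cite{BGO,LMP}, but the grand canonical mean-field theory of
\cite{MGMR} shows none in the absence of attraction. On the rigorous side,
orientational order is known for rigid rods on $\Z^2$ \cite{IVZ,DG,He}. We know
of no proof of either half of Flory's prediction, the discontinuity or the
ordering, for semiflexible polymers in three dimensions.

We consider the model on $\Z^3$ with vacancies and, as in \cite{Na}, with rings
allowed. Our first result is that, when the weight $b$ of a bend is small, the
density is a discontinuous function of the chemical potential
(Theorem~\ref{thm:jump}). The jump is large, from at most $6\sqrt b$ to at
least $3/5$. We then show that the dense phase has orientational long-range
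order, all the way down to the transition point (Theorem~\ref{thm:order}).
The limits of these results are described in Remark~\ref{rem:scope}.

The mechanism is the following. At zero chemical potential, a solution that
uses all three axes has pressure at least $10.3\,b^2$. If the straight segments
along two axes are forced to be short, the pressure is at most $(9+o(1))b^2$.
Now, a very long straight segment obstructs both coordinate planes that contain
it. A density $\lambda$ of such segments obstructs a fraction at least
$2\sqrt\lambda-\lambda$ of the sites, and for intermediate $\lambda$ the
resulting loss of entropy exceeds the gain in chemical potential. We do not
know the pressure of either phase to leading order. We avoid the need for it by
applying the chessboard estimate one site at a time, so that unobstructed sites
are compared with the true pressure.

The use of chessboard estimates \cite{FILS} to produce a forbidden gap goes back
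to Koteck\'y and Shlosman \cite{KS} (see also \cite{BK}). The fact that a
mesoscopic rectangle cannot be crossed by straight objects in both directions
was used, together with chessboard estimates, by Hadas and Peled \cite{HP} for
hard squares. Our lower bound on the pressure uses a lattice variant of the
particle dynamics of Arak and Surgailis \cite{AS}.

In Section~\ref{sec:model} we define the model and recall the chessboard
estimate, and in Section~\ref{sec:results} we state the results.
Sections~\ref{sec:lower} and~\ref{sec:upper} contain the two bounds on the
pressure. In Section~\ref{sec:ld} we turn them into large deviation estimates.
In Section~\ref{sec:regular} we describe the configurations that remain possible
in a mesoscopic cube. Section~\ref{sec:proofs} concludes with a Peierls argument.

\section{Model and background}\label{sec:model}

\subsection{Semiflexible polymers}
Let $\T_N=(\Z/N\Z)^3$ and $V=N^3$. Limits in $N$ are taken along $N=n!$, so
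that every fixed integer eventually divides $N$. A configuration $\omega$ is a
set of nearest-neighbor edges. Its state at the site $x$ is
\[
\omega_x:=\{v\in\{\pm e_1,\pm e_2,\pm e_3\}:\{x,x+v\}\in\omega\}.
\]
The site is \emph{empty} if $\omega_x=\emptyset$, and it is a \emph{monomer}
otherwise. It is \emph{$i$-straight} if $\omega_x=\{e_i,-e_i\}$, a \emph{bend}
if $\omega_x$ consists of two orthogonal vectors, and an \emph{end} if
$|\omega_x|=1$. Bends and ends are together called \emph{corners}.
For $b>0$, $u\ge0$ and $h\in\R$, set
\begin{equation}\label{eq:w}
w_{b,u,h}(\omega_x):=
\begin{cases}
1&\text{if $x$ is empty},\\
e^h&\text{if $x$ is straight},\\
be^h&\text{if $x$ is a bend},\\
ue^h&\text{if $x$ is an end},\\
0&\text{if }|\omega_x|\ge3.
\end{cases}
\end{equation}
The finite volume measure and the pressure are
\[
\PP_N(\omega):=\frac1{Z_N}\prod_{x\in\T_N}w_{b,u,h}(\omega_x),
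\qquad
p(b,u,h):=\lim_{N\to\infty}\frac1V\ln Z_N ,
\]
where $Z_N$ is the normalizing constant. The limit exists by
Lemma~\ref{lem:pressure}. Thus the components of $\omega$ are disjoint rings
and open chains, $\ln(1/b)$ is the bending energy and $h$ is the chemical
potential of a monomer. The case $u=0$, in which chains have no ends, is
included in all that follows.

When $b$ and $u$ are fixed we write $p(h)$. This is a convex function, and we
denote its one-sided derivatives by $p'_\pm(h)$. The \emph{density} of a set of
sites is the fraction of monomers in it.

A Gibbs measure on $\Z^3$ is a probability measure, supported on configurations
in which all sites have positive weight, such that the conditional law of any
finite set of edges, given the other edges, is proportional to the product of
\eqref{eq:w} over their endpoints. Weak limit points of $\PP_N$ are Gibbs
measures. Moreover, if $h_n\to h$, weak limits of Gibbs measures at $h_n$ are
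Gibbs measures at $h$.

\subsection{Chessboard estimates}
Consider a reflection of $\T_N$ in a pair of opposite planes that bisect edges.
Given the bisected edges, the two halves are independent and their laws are
mirror images. This is true for $\PP_N$ and for the uniform measure, so that
both are reflection positive.

Let $B$ be a box of sites whose side lengths divide $N/2$, and tile $\T_N$ by
translates of $B$. For a tile $t$, let $\vartheta_t$ be the map that carries $B$
to $t$ by successive reflections in the planes between tiles.

\begin{theorem}[\cite{FILS}; see also \cite{Bi}]\label{thm:chess}
Let $\mu$ be $\PP_N$ or the counting measure on configurations. For any
non-negative functions $F_t$ of $(\omega_x)_{x\in B}$,
\[
\int\prod_t\vartheta_tF_t\,d\mu\le
\prod_t\Big(\int\prod_s\vartheta_sF_t\,d\mu\Big)^{|B|/V}.
\]
\end{theorem}

We call \emph{weight} a non-negative function $f$ of the state of one site that
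is invariant under each reflection $e_i\mapsto-e_i$. Let
$Z_N(f):=\sum_\omega\prod_xf(\omega_x)$. When $B$ is a single site,
Theorem~\ref{thm:chess} gives, for any weights $(f_x)_{x\in\T_N}$,
\begin{equation}\label{eq:holder}
\sum_\omega\prod_xf_x(\omega_x)\le\prod_xZ_N(f_x)^{1/V}.
\end{equation}

\section{Main results}\label{sec:results}

Throughout, $c$ and $C$ are positive absolute constants, whose values may change
from line to line. We begin with the discontinuity of the density.

\begin{theorem}[First-order transition]\label{thm:jump}
There is $b_0>0$ such that, for all $0<b\le b_0$ and $0\le u\le b^3$, there
exists $h_c=h_c(b,u)\in[8b^2,Cb^2]$ with
\[
cb\le p'_-(h_c)\le6\sqrt b
\qquad\text{and}\qquad
p'_+(h_c)\ge\tfrac35 .
\]
\end{theorem}

The lower bound on $p'_-(h_c)$ says that the dilute phase is a genuine polymer
solution, in which chains meet at least on the scale $1/b$ of the persistence
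length. The next result describes the dense phase.

\begin{theorem}[Orientational order]\label{thm:order}
Let $b$, $u$ and $h_c$ be as in Theorem~\ref{thm:jump}. For every $h\ge h_c$
there is a translation invariant Gibbs measure $\nu^+$ such that
\begin{gather*}
\nu^+(0\text{ is a monomer})=p'_+(h)\ge\tfrac35,\\
\nu^+(0\text{ is $3$-straight})\le10\sqrt b,\qquad
\nu^+(0\text{ is a corner})\le Cb^2 .
\end{gather*}
In particular, $\nu^+$ is not invariant under the rotations of $\Z^3$.
At $h=h_c$ there is also a Gibbs measure $\nu^-$, invariant under all lattice
symmetries, with $\nu^-(0\text{ is a monomer})=p'_-(h_c)\le6\sqrt b$.
\end{theorem}

Notice that under $\nu^+$ there are at least $cb^{-2}$ monomers per corner,
whereas an isolated chain bends after about $b^{-1}$ steps.

\begin{remark}
The Legendre transform $\inf_h\{p(h)-h\rho\}$ is affine for
$\rho\in[6\sqrt b,3/5]$. Hence any fixed density in $(0,3/5]$ lies in the
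coexistence region once the chains are stiff enough.
\end{remark}

\begin{remark}\label{rem:scope}
Reflection positivity requires us to allow rings. We do not treat a single
chain, chains of a prescribed length, or the melting of the fully packed model.
Also, Theorem~\ref{thm:order} shows that one axis is almost unused. We expect
that a single axis dominates, but we do not exclude a stack of layers oriented
along the two remaining axes.
\end{remark}

\section{Lower bound on the pressure via a stochastic construction}\label{sec:lower}

We first collect two facts on general weights. Let $Z_n^{\rm free}(f)$ be the
sum of $\prod_{x\in[1,n]^3}f(\omega_x)$ over all configurations of the edges of
$\Z^3$ that have an endpoint in $[1,n]^3$.

\begin{lemma}\label{lem:pressure}
Let $f$ be a weight with $f(\emptyset)=1$. Then
\[
p(f):=\lim_{N\to\infty}N^{-3}\ln Z_N(f)=\lim_{n\to\infty}n^{-3}\ln Z^{\rm free}_n(f)
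\]
exists and is non-negative. For any other weight $g$,
\begin{equation}\label{eq:perturb}
p(f+g)\le p(f)+8\max g .
\end{equation}
\end{lemma}

\begin{proof}
The free partition function of a box is submultiplicative in each side length,
so the second limit exists. Cutting the torus open gives
$Z_N(f)\le Z_N^{\rm free}(f)$. Conversely, fix the best values for the $6n^2$
edges leaving $[1,n]^3$, and fill the eight octants of $\T_{2n}$ with reflected
configurations having those boundary values. This gives
$Z_{2n}(f)\ge(2^{-6n^2}Z_n^{\rm free}(f))^8$, so the two limits agree.

Expanding $\prod_x(f+g)(\omega_x)$ and applying \eqref{eq:holder} to each term,
we get $Z_N(f+g)^{1/V}\le Z_N(f)^{1/V}+Z_N(g)^{1/V}$. Since $Z_N(f)\ge1$ and
there are $8^V$ configurations, \eqref{eq:perturb} follows.
\end{proof}

\begin{proposition}\label{prop:lower}
For all small $b$ and all $u\ge0$, we have $p(b,u,0)\ge10.3\,b^2$.
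\end{proposition}

\begin{proof}
By monotonicity we may take $u=0$. Let $f$ be equal to $w_{b,0,0}$, except that
the state with all six edges receives the value $b^3$. By \eqref{eq:perturb},
it is enough to bound $p(f)$ from below.

Encode the state of $x$ by the sets $S=\{i:-e_i\in\omega_x\}$ and
$S'=\{i:e_i\in\omega_x\}$ of incoming and outgoing directions. Put
$r=\sqrt2\,b$, and define a Markov kernel on the subsets of $\{1,2,3\}$ as
follows: for $i\ne j$,
\begin{gather*}
\kappa(\emptyset,\{i,j\})=r^2,\qquad \kappa(\emptyset,\emptyset)=1-3r^2,
\qquad \kappa(\{i,j\},\emptyset)=1,\\
\kappa(\{i\},\{j\})=b,\qquad \kappa(\{i\},\{i\})=1-2b,\qquad
\kappa(\{1,2,3\},\{1,2,3\})=1 .
\end{gather*}
The product measure $\pi(S)=r^{|S|}(1+r)^{-3}$ is reversible for $\kappa$.

Let the edges entering $[1,n]^3$ through its three lower faces be present
independently with probability $r/(1+r)$. Visit the sites in lexicographic
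order, and at each of them draw $S'$ from $\kappa(S,\cdot)$. Consider the edges
that have been drawn and whose upper endpoint has not been visited. Each step
replaces three of them by three new ones, and $\pi$ is invariant. By induction
these edges remain independent with the same law. Hence at each site $(S,S')$
has law $\pi(S)\kappa(S,S')$.

A configuration has probability at most $\prod_x\kappa(S_x,S'_x)$, so Jensen's
inequality gives
\[
p(f)\ge\sum_{S,S'}\pi(S)\kappa(S,S')\ln\frac{f(S,S')}{\kappa(S,S')}.
\]
Up to the factor $(1+r)^{-3}$, the terms with $|S|=0,1,2,3$ add up, respectively, to
\[
3r^2+3r^2\ln\frac b{r^2}+O(b^4),\qquad 6rb+O(b^3),\qquad 3r^2\ln b,\qquad r^3\ln b^3 .
\]
The total is $6(1-\ln2+\sqrt2)\,b^2+o(b^2)$, and $6(1-\ln 2+\sqrt2)>10.32$.
\end{proof}

\section{Upper bound on the pressure via the transfer matrix}\label{sec:upper}

We now consider a model in which long segments along two axes are penalized,
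while those along the third are slightly favored. From now on $m:=25/3$.

\begin{proposition}\label{prop:upper}
Let $\beta>0$ and $W_1,W_2\ge1$ satisfy $\delta:=\beta\sqrt{W_1W_2}\le1/8$.
Let $f$ be the weight equal to $1$ on the empty state, to $t_i:=e^{-1/W_i}$ on
the $i$-straight state for $i=1,2$, to $e^{m\beta^2}$ on the $3$-straight state,
to $\beta$ on bends, and to $0$ otherwise. Then
\[
p(f)\le(9+C\delta)\beta^2 .
\]
\end{proposition}

The matrices below are indexed by sets $\xi$ of sites, whose elements we call
particles. The matrix $\sigma_x$ changes the occupation of $x$, $P_x$ is the
projection on $\{x\notin\xi\}$, and $\cN$ is multiplication by $|\xi|$. The
constant $9$ comes from the following one-dimensional inequality.

\begin{lemma}\label{lem:row}
On the subsets of $\{1,\dots,N\}$ we have, in the sense of quadratic forms,
\[
\sum_{x<y}\sigma_x\sigma_y\prod_{x<z<y}P_z\ \le\ \frac92(N-\cN)+\frac13\,\cN .
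\]
\end{lemma}

\begin{proof}
Let $\xi$ have $n$ particles, and let $g_0,\dots,g_n$ be the numbers of empty
sites in the gaps that they define, so that $\sum g_j=N-n$. The left-hand side
is the adjacency matrix of a graph with two kinds of edges $\{\xi,\xi'\}$.
We bound $2F(\xi)F(\xi')$ on each edge, for a real function $F$.

In the first kind, one particle moves without passing another, and we use the
bound $F(\xi)^2+F(\xi')^2$. The number of such edges at $\xi$ is
$\sum_{j=1}^n(g_{j-1}+g_j)\le2(N-n)$.

In the second kind, $\xi'$ is obtained by adding two particles to a gap of
$\xi$ of size $g\ge2$, and we use the bound
\[
\frac3{g-1}F(\xi)^2+\frac{g-1}3F(\xi')^2 .
\]
The edges that add a pair to $\xi$ give $F(\xi)^2$ the coefficient
$\sum_{j:g_j\ge2}\binom{g_j}2\frac3{g_j-1}\le\frac32(N-n)$. Removing the
particles $j$ and $j+1$ leaves a gap of size $g_{j-1}+g_j+g_{j+1}+2$. So the
edges that remove a pair give it the coefficient
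\[
\frac13\sum_{j=1}^{n-1}(g_{j-1}+g_j+g_{j+1}+1)\le(N-n)+\frac n3 .
\]
Adding the three contributions gives the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
Write $Z_N(f)=\operatorname{Tr}M^N$, where $M(\xi,\xi')$ is the total weight of
a layer $(\Z/N\Z)^2$ orthogonal to $e_3$, given the sets $\xi,\xi'$ of sites
whose lower and upper edges are present. The sites of $\xi\cap\xi'$ are
$3$-straight. The edges in the layer form disjoint self-avoiding paths and
cycles. The endpoints of the paths are exactly the sites of
$\xi\triangle\xi'$, and they are bends. All their other sites lie outside
$\xi\cup\xi'$.

For a path or cycle $\gamma$, let $f(\gamma)$ be the product of the weights of
its sites. Set
$A_\gamma:=f(\gamma)\sigma_x\sigma_y\prod_{z\in\gamma\setminus\{x,y\}}P_z$ for a
path with endpoints $x,y$, and $A_\gamma:=f(\gamma)I$ for a cycle. We claim that,
entry by entry,
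\[
M\le e^{\Gamma},\qquad \Gamma:=m\beta^2\cN+\sum_\gamma A_\gamma .
\]
Indeed, expand $e^\Gamma$ in its time-ordered series around $m\beta^2\cN$. All
terms are non-negative. A family of $n$ paths and cycles that contributes to
$M(\xi,\xi')$ appears in $n!$ orders, each integrated over a simplex of volume
$1/n!$. The sites of $\xi\cap\xi'$ remain occupied throughout, so the integrand
is at least $e^{m\beta^2|\xi\cap\xi'|}\prod f(\gamma)$. This proves the claim.

It follows that $Z_N(f)\le2^{N^2}e^{N\|\Gamma\|}$, and it remains to show that
$\|\Gamma\|\le(9+C\delta)\beta^2N^2+o(N^2)$. We repeatedly use that the norm of a
non-negative matrix is monotone in its entries, and that
$\sum_{a\ge1}t_i^{a-1}\le2W_i$.

\medskip\noindent\emph{Straight paths.}
Cut each of the $2N$ rows of the layer at one edge. The straight paths through
these edges contribute $O(N)$ to the norm. For the others we bound $f(\gamma)$
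by $\beta^2$ and apply Lemma~\ref{lem:row} in every row. Including the term
$m\beta^2\cN$, we obtain at most
\[
\beta^2\big[\,9(N^2-\cN)+\tfrac23\cN+m\cN\,\big]=9\beta^2N^2 .
\]

\medskip\noindent\emph{Paths with $j\ge2$ straight segments.}
For a site $z$ and $v=\pm e_i$, $i\in\{1,2\}$, let
\[
E_{z,v}:=\sum_{a=1}^{N-1}t_i^{a-1}\sigma_{z+av}\prod_{0<a'<a}P_{z+a'v}.
\]
Write $E_{z,v}=D+D^{\mathsf T}$, where $D$ removes a particle. Only the first
particle along the ray can be removed, so the column sums of $D$ are at most
$1$. Its row sums are at most $2W_i$. Therefore
$\|E_{z,v}\|\le2\sqrt{2W_i}$.

Fix the interior bends of the path and the directions of its first and last
segments. After discarding projections, the sum over the lengths of these two
segments is bounded by a product of two matrices $E_{z,v}$. Counting both
signs, an extreme segment along $e_i$ thus contributes a factor $4\sqrt{2W_i}$,
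and an interior one a factor $4W_i$. There are $N^2$ positions for the first
interior bend and two choices for the first axis. Since the axes alternate, the
total norm is at most
\[
2N^2\beta^{j+1}\cdot32\cdot4^{j-2}(W_1W_2)^{(j-1)/2}
=64\,\beta^2N^2\,\delta\,(4\delta)^{j-2}.
\]
The sum over $j\ge2$ is at most $128\,\delta\beta^2N^2$.

\medskip\noindent\emph{Cycles.}
Cycles without bends have total weight $N(t_1^N+t_2^N)=o(1)$. Any other cycle
has $2j\ge4$ segments. Given their directions, one length along each axis is
determined by the other lengths. The total weight is at most
\[
N^2\sum_{j\ge2}(2\beta)^{2j}(4W_1W_2)^{j-1}
=4\beta^2N^2\sum_{j\ge2}(16\delta^2)^{j-1}\le C\delta\beta^2N^2 .\qedhere
\]
\end{proof}

\section{Large deviations for obstructed sites}\label{sec:ld}

The aim of this section is to apply Proposition~\ref{prop:upper} only at those
sites where the configuration itself forces the segments to be short.

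\subsection{Crossings and penalties}
A \emph{patch} is a rectangle of sites in a plane orthogonal to a coordinate
axis. If $e_i$ is parallel to it, the patch is \emph{$i$-crossed} when one of
its rows along $e_i$ consists entirely of $i$-straight sites. No patch is
crossed in both of its directions, because the two rows would share a site.

\begin{lemma}\label{lem:penalty}
If a patch $S$ has length $a$ along $e_i$ and is not $i$-crossed, then for all $\theta>0$
\begin{equation}\label{eq:penalty}
\prod_{x\in S}\exp\Big(\theta\,\one\{x\text{ is a corner}\}
-\frac\theta a\,\one\{x\text{ is $i$-straight}\}\Big)\ge1 .
\end{equation}
\end{lemma}

\begin{proof}
A row along $e_i$ that contains an $i$-straight site also contains a site which
is adjacent to an $i$-straight site of the row, but is not $i$-straight itself.
This site has an edge along $e_i$, so it is a corner. The product over each row
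is therefore at least $1$.
\end{proof}

As a first application we obtain the order of magnitude of the pressure.

\begin{lemma}\label{lem:apriori}
For small $b$ and $u\le b^2$, we have $p(b,u,0)\le Cb^2$. If moreover
$u\le b^3$, $h\ge0$ and $s\in[0,1]$, then
\begin{equation}\label{eq:tilt}
p(e^sb,e^su,h)\le p(b,u,h)+Csb^2 .
\end{equation}
\end{lemma}

\begin{proof}
Tile all planes by squares of side $a=\lfloor1/(200b)\rfloor$, and choose in
each square a direction in which it is not crossed. There are $2^{3V/a^2}$
choices. For a fixed choice, multiply the weight of each compatible
configuration by the factors \eqref{eq:penalty} with $\theta=1$. Each site lies
in three squares, and no axis is parallel to all of them, so at least two
directions are penalized there. Corners gain a factor $e^3$. By
Proposition~\ref{prop:upper} with $\beta=e^3b$ and $W_1=W_2=a$, and by
\eqref{eq:perturb} for the ends, each resulting site weight has pressure at most
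$Cb^2$. The first claim now follows from \eqref{eq:holder}.

The configuration in which all sites are $1$-straight shows that
$p(b,u,h)\ge h$. Hence, for $h\ge0$,
\[
p(eb,eu,h)\le h+p(eb,eu,0)\le p(b,u,h)+Cb^2,
\]
and \eqref{eq:tilt} follows by convexity in $s$.
\end{proof}

From now on $b$ is small, $0\le u\le b^3$ and, unless stated otherwise, $h\ge0$.
The symbol $o(\cdot)$ refers to $b\to0$, uniformly in $u$ and $h$, with the limit
$N\to\infty$ taken first. Setting $G:=p(0)$, we have shown that
\begin{equation}\label{eq:G}
10.3\,b^2\le G\le Cb^2,\qquad p(h)\ge\max\{G,h\}.
\end{equation}

\subsection{Blocked and frustrated sites}
We fix the scales
\[
k:=\lceil b^{-1/8}\rceil,\qquad R:=k^6,\qquad L:=k^9,\qquad H:=k^{11},
\qquad\theta:=k^{-1/4}.
\]
Since $b^2=(1+o(1))k^{-16}$, they satisfy
\begin{equation}\label{eq:scales}
\frac1{L^2}\le\frac1{RH}=o(b^2),\qquad
\frac{b\sqrt{RL}}\theta=o(1),\qquad b^2=o\Big(\frac\theta H\Big).
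\end{equation}
A \emph{strip} is a patch of size $H\times R$. We call it \emph{crossed} if it is
crossed along its long side.

Let $\Lambda$ be a cube of side $H$. Its \emph{sections} are the $3H$ patches of
size $H\times H$ that it contains. Each section is tiled by squares of side $L$,
and in two ways by strips. These tiles and the sections themselves are the
\emph{grid patches} of $\Lambda$. Every site lies in $12$ grid patches. The
\emph{grid cubes} are the cubes of side $R$ that tile $\Lambda$.

\begin{definition}
An \textbf{$i$-line} of $\Lambda$ is a row of $\Lambda$ along $e_i$ made of
$i$-straight sites. A monomer on no line is \textbf{stray}. A site $x\in\Lambda$ is
\begin{itemize}
\item \textbf{blocked} if it lies in a crossed grid strip;
\item \textbf{dead} if, for each $i$, one of the two sections through $x$
parallel to $e_i$ contains no $i$-line;
\item \textbf{frustrated} if it is blocked and dead.
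\end{itemize}
\end{definition}

Sites on lines are blocked. The next isoperimetric inequality shows that many
more sites are. Let $\psi(\lambda):=2\sqrt\lambda-\lambda$, an increasing
function on $[0,1]$.

\begin{lemma}\label{lem:iso}
If a grid cube $Q$ has density $\varphi_Q$, and a fraction $s_Q$ of its sites are
stray, then the fraction of its sites that are blocked is at least
$\psi(\varphi_Q)-2\sqrt{s_Q}$.
\end{lemma}

\begin{proof}
Say that an $R\times R$ slice of $Q$ has type $i$ if the grid strip with long
side along $e_i$ that contains it is crossed. The crossing row passes through the
slice, so a slice has at most one type. Let $a_{ji}$ be the fraction of the
slices orthogonal to $e_j$ that have type $i$, and let $a_j=\sum_ia_{ji}$.
An $i$-line lies in two slices of type $i$. Hence the fraction
$\lambda=\varphi_Q-s_Q$ of sites on lines satisfies
\[
\lambda\le a_{21}a_{31}+a_{12}a_{32}+a_{13}a_{23}.
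\]
For each $j$, the right-hand side is affine in the pair $(a_{ji})_{i\ne j}$.
For given $a_1,a_2,a_3$ it is therefore maximal when each pair has a zero entry,
and then at most one of the three products survives. So $\lambda\le a_ja_l$ for
some $j\ne l$. The blocked fraction is at least
\[
a_j+a_l-a_ja_l\ge\psi(a_ja_l)\ge\psi(\lambda)\ge\psi(\varphi_Q)-2\sqrt{s_Q}.\qedhere
\]
\end{proof}

\subsection{The large deviation estimates}
Tile $\T_N$ by cubes of side $H$. Let $\varphi$, $\chi$, $\eta$ and $\zeta$ be the
fractions of the sites of $\T_N$ that are, respectively, monomers, corners,
blocked and frustrated. Set
\[
\Delta:=1.3\,(\eta-\varphi)-\tfrac23\varphi .
\]
A stray $i$-straight site has a corner in its row along $e_i$. Consequently,
\begin{equation}\label{eq:stray}
\chi\le k^{-15}\quad\Longrightarrow\quad
\text{at most $(3H+1)\chi V\le4k^{-4}V$ sites are stray.}
\end{equation}

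\begin{proposition}\label{prop:ld}
Write $J(E):=\limsup_NV^{-1}\ln\PP_N(E)$. For $s\in[0,1]$,
\[
J(\chi>k^{-15})\le-b^2,\qquad
J(\Delta\ge s)\le-sb^2+o(b^2),\qquad
J(\zeta\ge s)\le-sb^2+o(b^2).
\]
Moreover, $p(mb^2)\le G+o(b^2)$.
\end{proposition}

\begin{proof}
The exponential Markov inequality and \eqref{eq:tilt} give
$J(\chi>k^{-15})\le-k^{-15}+Cb^2\le-b^2$.

For the other claims, divide the configurations into classes according to the
value of $\varphi$ and to the directions in which each grid patch is crossed.
By \eqref{eq:scales} there are $e^{o(b^2)V}$ classes, so it suffices to bound
the weight of one class. The class determines which sites are blocked and which
are frustrated.

Multiply the weight of each configuration in the class by the factors
\eqref{eq:penalty}, for every grid patch and every direction in which it is not
crossed. A corner gains at most a factor $e^{24\theta}$. Let $x$ be blocked, and
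let $e_j$ be the short direction of a crossed grid strip through $x$. Then the
$j$-straight state at $x$ receives a factor $e^{-\theta/R}$. The grid square of
side $L$ through $x$ orthogonal to $e_j$ gives a factor $e^{-\theta/L}$ to the
straight state in a second direction. If $x$ is frustrated, the third direction
receives a factor $e^{-\theta/H}$ as well.

Let $f_*$ be the weight of Proposition~\ref{prop:upper} with
$\beta=e^{25\theta}b$, $W_1=2R/\theta$ and $W_2=2L/\theta$, modified so that ends
have weight $e^{25\theta}u$. By \eqref{eq:scales}, \eqref{eq:perturb} and
\eqref{eq:tilt},
\begin{equation}\label{eq:fstar}
p(f_*)\le9b^2+o(b^2),\qquad
p(e^{24\theta}b,e^{24\theta}u,h)\le p(h)+o(b^2).
\end{equation}

\medskip\noindent\emph{The bound for $\Delta$.}
We may restrict to configurations with $\chi\le k^{-15}$. Take the factor
$e^{h\varphi V}$ out of the weight. By \eqref{eq:stray}, at least
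$(\varphi-4k^{-4})V$ blocked sites are straight. So the weight does not
decrease if we give a factor $e^{mb^2}$ to each straight blocked site and
multiply the total by $e^{-mb^2(\varphi-4k^{-4})V}$. After this, the weight at
a blocked site is at most $f_*$, up to a permutation of the axes. At any other
site it is at most $w_{e^{24\theta}b,e^{24\theta}u,0}$. By \eqref{eq:holder} and
\eqref{eq:fstar}, the configurations under consideration have total weight at most
\begin{equation}\label{eq:class}
\exp\Big(V\big[(h-mb^2)\varphi+(1-\eta)G+9b^2\eta+o(b^2)\big]\Big).
\end{equation}
Taking $h=mb^2$ and recalling that $G\ge9b^2$, we obtain $p(mb^2)\le G+o(b^2)$.

For general $h$, \eqref{eq:G} gives $p(h)\ge(1-\varphi)G+\varphi h$. The square
bracket in \eqref{eq:class} therefore exceeds $p(h)$ by at most
\[
\tfrac23b^2\varphi-(\eta-\varphi)(G-9b^2)+o(b^2)\le-b^2\Delta+o(b^2).
\]
Here we used $\eta-\varphi\ge-4k^{-4}$ and $1.3\,b^2\le G-9b^2\le Cb^2$.

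\medskip\noindent\emph{The bound for $\zeta$.}
This time we keep the chemical potential in the site weights. Let
$h_0=\min\{h,\theta/H\}$. The weight at a frustrated site is at most
$e^{h-h_0}f_*$, up to a permutation of the axes. In \eqref{eq:holder} it
contributes at most $h-h_0+9b^2+o(b^2)$ to the exponent. This is at most
$p(h)-b^2$: use $p(h)\ge10.3\,b^2$ if $h_0=h$, and use $p(h)\ge h$ and
\eqref{eq:scales} if $h_0=\theta/H$. By \eqref{eq:fstar}, every other site
contributes at most $p(h)+o(b^2)$. So the class has weight at most
$\exp(V[p(h)-\zeta b^2+o(b^2)])$.
\end{proof}

\section{Analysis of regular cubes}\label{sec:regular}

We single out four kinds of local events:
\begin{itemize}
\item[(E1)] a cube of side $R$ has density in $[1/10,5/8]$;
\item[(E2)] a strip is crossed and has density at most $5/8$;
\item[(E3)] a strip contains more than $k^2$ corners;
\item[(E4)] in a cube of side $H$, at least $1/100$ of the sites are frustrated.
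\end{itemize}
Each of them depends only on the states in its box, and is invariant under the
reflections of that box.

\begin{lemma}\label{lem:rare}
Let $E$ be one of these events and let $B$ be its box. For all large $N$,
\[
\PP_N\Big(\bigcap_t\vartheta_tE\Big)^{|B|/V}\le e^{-ck}.
\]
\end{lemma}

\begin{proof}
By translation invariance, we may assume that the tiles are aligned with the
grid of Section~\ref{sec:ld}. Suppose that $E$ occurs in every tile. For (E3)
this gives $\chi>k^{-15}$, and for (E4) it gives $\zeta\ge1/100$. For (E2) we
have $\eta=1$ and $\varphi\le5/8$, so that $\Delta\ge0.07$.

For (E1), either $\chi>k^{-15}$, or Lemma~\ref{lem:iso}, \eqref{eq:stray} and
Jensen's inequality give
\[
\Delta\ge\min_{1/10\le\lambda\le5/8}
\Big\{2.6\,(\sqrt\lambda-\lambda)-\tfrac23\lambda\Big\}-o(1).
\]
The function in braces is concave, and it exceeds $0.49$ at $1/10$ and $0.013$ at
$5/8$. Hence $\Delta\ge1/100$.

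In all cases Proposition~\ref{prop:ld} bounds the probability by $e^{-b^2V/200}$.
To conclude, note that $b^2|B|\ge b^2RH\ge k$.
\end{proof}

For $x\in\Z^3$ let $\Lambda_x:=x+[0,H)^3$. We call $x$ \emph{regular} if none of
(E1)--(E4) occurs for any box contained in $\Lambda_x$, in any position. Its
\emph{type} is
\[
\tau(x):=\{i:\Lambda_x\text{ has an $i$-line}\}.
\]
The rest of the section is deterministic.

\begin{lemma}\label{lem:regular}
Let $x$ be regular.
\begin{itemize}
\item[(a)] In each strip contained in $\Lambda_x$, the fraction of stray sites is
at most $4k^{-4}$. The same is therefore true of $\Lambda_x$.
\item[(b)] If $\tau(x)\ne\emptyset$, every cube of side $R$ in $\Lambda_x$ has
density larger than $5/8$.
\item[(c)] Let $\Pi$ be a section orthogonal to $e_l$ that contains an $i$-line.
Suppose that at least a fraction $q\ge1/2$ of the sections orthogonal to $e_i$
contain no $l$-line. Then the fraction $a$ of the rows of $\Pi$ along $e_i$ that
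are lines satisfies $(1-a)q\le2/5$.
\item[(d)] The type $\tau(x)$ has at most two elements.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let the strip $S$ be long along $e_1$ and orthogonal to $e_3$. It has at most
$k^2$ corners, hence at most $k^2H$ stray $1$-straight sites. Its section has at
most $k^2H/R$ corners, and a row along $e_2$ meets $S$ in $R$ sites. So $S$ has
at most $k^2H$ stray $2$-straight sites. The rows along $e_3$ through $S$ are
covered by $H$ strips, so $S$ has at most $k^2H$ stray $3$-straight sites. The
total is at most $4k^2H=4k^{-4}RH$.

\medskip
(b) A unit shift changes the density of a cube of side $R$ by at most $1/R$.
Since (E1) does not occur, it is enough to find one such cube with density at
least $1/10$. Say that there is a $1$-line. Let $S$ be a strip orthogonal to
$e_3$ that contains it, and let $B\subset\Lambda_x$ be a box of size
$H\times R\times R$ that contains $S$. By (a) and the absence of (E2), lines
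cover at least $3/5$ of $S$, and none of them is a $2$-line.

If $3$-lines cover at least $3/10$ of $S$, then $B$ has density at least $3/10$.
Otherwise $1$-lines do. Then at least $3/10$ of the strips in $B$ orthogonal to
$e_2$ are crossed, and $B$ has density at least
$\frac3{10}\cdot\frac58>\frac1{10}$. In both cases $B$ contains the required cube.

\medskip
(c) Take a crossed strip in $\Pi$, long along $e_i$, and let $a'$ be the fraction
of its rows that are lines. Consider a site of the strip that is on none of these
lines, and whose section orthogonal to $e_i$ has no $l$-line. All lines contained
in $\Pi$ are $i$-lines, so this site is empty or stray. Such sites make up at
least a fraction $(1-a')q$ of the strip. Therefore
\[
(1-a')q\le\tfrac38+4k^{-4}\le\tfrac25 .
\]
In particular $a'\ge1/5$, so the strip is still crossed after a unit shift
sideways. By induction, the inequality holds for every strip in $\Pi$ that is
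long along $e_i$. Averaging over a tiling of $\Pi$ gives the claim.

\medskip
(d) Suppose that $\tau(x)=\{1,2,3\}$. By (a), (b) and Lemma~\ref{lem:iso}, the
blocked fraction of $\Lambda_x$ is at least $\psi(5/8)-o(1)>0.95$. Since (E4)
does not occur, the dead fraction is at most $0.06$.

Read indices modulo $3$. Color a section orthogonal to $e_n$ white if it has no
$(n+1)$-line, and black otherwise. A black section has no $(n-1)$-line. Hence a
site whose three sections have the same color is dead.

For two of the three families of sections, the same color is used by at least
half of the family. We shall only use which lines are absent, so the colors play
symmetric roles. After relabeling the axes, we may assume that the fractions
$q_n$ of white sections orthogonal to $e_n$ satisfy $q_1,q_2\ge1/2$.

Let $\Pi$ be a section orthogonal to $e_3$ that contains a $2$-line. White
sections orthogonal to $e_2$ have no $3$-line, so (c) applies with $i=2$, $l=3$
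and $q=q_2$. White sections orthogonal to $e_1$ have no $2$-line, so
$1-a\ge q_1$. We get $q_1q_2\le2/5$. Together with $(2q_1-1)(2q_2-1)\ge0$, this gives
\[
(1-q_1)(1-q_2)\ge\tfrac12-q_1q_2\ge\tfrac1{10}.
\]
The dead fraction is then at least
\[
q_1q_2q_3+(1-q_1)(1-q_2)(1-q_3)\ge\tfrac14q_3+\tfrac1{10}(1-q_3)\ge\tfrac1{10},
\]
a contradiction.
\end{proof}

\begin{lemma}\label{lem:neighbors}
Let $x$ and $y$ be regular nearest neighbors. If $\tau(x)\ne\emptyset$, then
$\tau(x)\cap\tau(y)\ne\emptyset$. If $\tau(x)=\{i,j\}$ with $i\neq j$, and
$y-x\in\{\pm e_i,\pm e_j\}$, then $\tau(y)=\tau(x)$.
\end{lemma}

\begin{proof}
A line of $\Lambda_x$ gives a line of $\Lambda_y$, unless it lies outside
$\Lambda_y$ or the site added to it is a corner. If $\tau(x)\ne\emptyset$, then
$\Lambda_x$ has at least $H^2/2$ lines, by parts (a) and (b) of
Lemma~\ref{lem:regular}. At most $H+k^2H^2/R$ of them are lost, which proves the
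first claim.

Let $\tau(x)=\{1,2\}$, say. There are no $3$-lines, so
Lemma~\ref{lem:regular}(c) applies with $q=1$. For $i=1,2$ it gives a section
orthogonal to $e_3$ with at least $3H/5$ $i$-lines. A unit shift orthogonal to
$e_3$ destroys at most $1+k^2H/R$ of them. Thus $\tau(y)\supset\{1,2\}$, and
equality follows from Lemma~\ref{lem:regular}(d).
\end{proof}

\section{Phase coexistence and orientational order}\label{sec:proofs}

Fix $h\ge0$, and let $\nu$ be a weak limit point of $\PP_N$. It is a Gibbs
measure, invariant under all lattice symmetries. For $z\in\Z^3$, the
\emph{block} $z$ is the set $Hz+[0,H]^3$. We say that $z$ is \emph{good} if all
points of this block are regular, and \emph{bad} otherwise.

\begin{lemma}\label{lem:peierls}
Any $n$ given distinct blocks are all bad with $\nu$-probability at most $e^{-ckn}$.
\end{lemma}

\begin{proof}
We work on $\T_N$, with $N$ large. The event that $z$ is bad is a union of at
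most $CH^3$ events (E1)--(E4), whose boxes lie in $Hz+[0,2H)^3$. Let $E$ be one
of them, and reflect it through a tiling by cubes of side $2H$. The images
include all translates of $E$ by $4H\Z^3$, and the boxes of these translates
belong to a single tiling. By Theorem~\ref{thm:chess} and Lemma~\ref{lem:rare},
all the images occur with probability at most $\exp(-ckV/(4H)^3)$.

Among the $n$ blocks, at least $n/8$ are congruent modulo $2$. Their cubes of
side $2H$ belong to a single tiling. We expand the unions and apply
Theorem~\ref{thm:chess} to this tiling. This yields the bound
$(CH^3e^{-ck/8})^{n/8}$, which suffices because $H=k^{11}$.
\end{proof}

Two points of $\Z^3$ are $*$-adjacent if their $\ell^\infty$ distance is $1$. By
Lemma~\ref{lem:peierls}, the $*$-components of the bad set are almost surely
finite. Let $U$ be the union of their bounding boxes. Let $\cC$ be the set of
points that are neither in $U$ nor separated from infinity by a $*$-component of
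$U$. Finally, let $T$ be the union of the types $\tau(x)$ over all points $x$ of
the blocks in $\cC$.

\begin{proposition}\label{prop:types}
We have $\nu(0\notin\cC)\le k^{-4}$. Almost surely, $|T|\le2$, and the types of
the points of the blocks in $\cC$ are either all empty or all non-empty.
\end{proposition}

\begin{proof}
Suppose that a given point is $*$-connected in $U$ to distance $d\ge0$. Then
there is a chain of distinct bad components, of sizes $s_1,\dots,s_n$ with
$s=\sum s_j>d$, such that the first bounding box contains the point and
consecutive boxes are at distance at most $1$. With $s_0=0$, the number of chains
with given sizes is at most $\prod_jC^{s_j}(s_{j-1}+s_j)^3$. So there are at
most $C^s$ chains of total size $s$, and by Lemma~\ref{lem:peierls} the
probability is at most $e^{-ck(d+1)}$.

Thus the $*$-components of $U$ are almost surely finite. If $0\notin\cC$, some
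point $de_1$ with $d\ge0$ is $*$-connected in $U$ to distance $d$. Summing over
$d$ gives the first claim.

We use the standard fact that, in $\Z^2$ and $\Z^3$, the exterior $*$-boundary of
a finite $*$-connected set is connected (see \cite{Ti}). It allows a path to be
rerouted around each component that it meets, and has two consequences.
\begin{itemize}
\item[(i)] Any two points of $\cC$ are joined by a path outside $U$.
\item[(ii)] Any two points outside $U$ that lie in a plane orthogonal to a
coordinate axis are joined by a path of good points in that plane.
\end{itemize}
For (ii), note that a point surrounded in the plane by a $*$-connected bad set
lies in the bounding box of that set, and hence in $U$.

We claim that at most one type with two elements occurs in the blocks outside $U$.
Otherwise, after relabeling the axes, there are points $x$ and $x'$, in blocks
$z,z'\notin U$, with $\tau(x)=\{1,2\}$ and $\tau(x')=\{1,3\}$. The line
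$\{(t,z'_2,z_3):t\in\Z\}$ is not contained in $U$. Choose a point of it outside
$U$, and let $y=(Ht,x'_2,x_3)$, which belongs to the corresponding block. By
(ii), $y$ is joined to $x$ by a path of regular points with constant third
coordinate, and to $x'$ by one with constant second coordinate. Then
Lemma~\ref{lem:neighbors} gives $\tau(y)=\{1,2\}$ and $\tau(y)=\{1,3\}$, which is absurd.

By (i), the points of the blocks in $\cC$ lie in one connected set of regular
points, all in blocks outside $U$. By Lemma~\ref{lem:neighbors}, the types on
this set are all empty or all non-empty, and in the latter case the types of
neighbors intersect. If all types are singletons, they coincide. If not, they are
all contained in the unique type with two elements. In either case $|T|\le2$.
\end{proof}

\begin{proposition}\label{prop:gap}
Suppose that $p$ is differentiable at $h\ge0$. Then either $p'(h)\le6\sqrt b$, or
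$p'(h)\ge3/5$ and there is a measure $\nu^+$ with the properties stated in
Theorem~\ref{thm:order}.
\end{proposition}

\begin{proof}
By differentiability, for each $s>0$ the probability that the density of $\T_N$
differs from $p'(h)$ by at least $s$ is exponentially small in $V$ (see
\cite{El}, Thm.~II.6.3). Apply Theorem~\ref{thm:chess} to the events that a cube
of side $n$ has density at least $p'(h)+s$, or at most $p'(h)-s$. Their
$\nu$-probabilities are then exponentially small in $n^3$. So the density of
$[0,n)^3$ converges to $p'(h)$ almost surely.

Let $A$ be an event of positive probability that is invariant under $H\Z^3$.
It agrees almost surely with a tail event, so $\nu(\,\cdot\,|A)$ is an
$H\Z^3$-invariant Gibbs measure (see \cite{Ge}, Prop.~14.9 and Thm.~7.7). By the
previous paragraph, the mean density of $\Lambda_0$ under this measure is $p'(h)$.

If $\nu(T=\emptyset)\ge1/2$, take $A=\{T=\emptyset\}$. On $A\cap\{0\in\cC\}$ all
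monomers of $\Lambda_0$ are stray. Lemma~\ref{lem:regular}(a) and
Proposition~\ref{prop:types} give
\[
p'(h)\le4k^{-4}+2k^{-4}\le6\sqrt b .
\]

Otherwise, since $|T|\le2$, there is an $i$ such that
$A=\{T\ne\emptyset,\ i\notin T\}$ has probability at least $1/6$. On
$A\cap\{0\in\cC\}$, the cube $\Lambda_0$ has density larger than $5/8$ and all its
$i$-straight sites are stray. Hence $p'(h)\ge\frac58(1-6k^{-4})\ge\frac35$, and
the conditional mean fraction of $i$-straight sites is at most
$4k^{-4}+6k^{-4}\le10\sqrt b$. By Jensen's inequality and \eqref{eq:tilt} we have
$\nu(0\text{ is a corner})\le Cb^2$, and conditioning on $A$ costs at most a factor
$6$. To obtain $\nu^+$, average $\nu(\,\cdot\,|A)$ over the shifts in $[0,H)^3$ and
permute the axes so that $i=3$.
\end{proof}

We can now prove the results of Section~\ref{sec:results}.

\begin{proof}[Proof of Theorem~\ref{thm:jump}]
Define $h_c:=\inf\{h:p'_+(h)>1/2\}$. By convexity and the last claim of
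Proposition~\ref{prop:ld},
\[
p'_+(8b^2)\le\frac{p(mb^2)-G}{(m-8)b^2}=o(1),
\]
while \eqref{eq:G} gives $p'_+(3G)\ge(p(3G)-G)/(3G)\ge2/3$. So
$8b^2\le h_c\le Cb^2$. Approaching $h_c$ from either side through points of
differentiability, we obtain from Proposition~\ref{prop:gap} that
$p'_-(h_c)\le6\sqrt b$ and $p'_+(h_c)\ge3/5$.

Finally, let $K$ be a large absolute constant. Proposition~\ref{prop:upper} with
$\beta=b$ and $W_1=W_2=1/(Kb)$, together with \eqref{eq:perturb}, gives
$p(-Kb)\le10\,b^2$. Therefore
\[
p'_-(h_c)\ge\frac{p(0)-p(-Kb)}{Kb}\ge\frac{0.3}K\,b .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:order}]
Let $h\ge h_c$, and let $h_n\downarrow h$ be points of differentiability with
$h_n>h$. The second alternative of Proposition~\ref{prop:gap} holds at each $h_n$,
and $p'(h_n)\to p'_+(h)$. Any weak limit point of the corresponding measures has
the required properties. Under it, the origin is $1$-straight or $2$-straight with
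probability at least $1/2$, so the measure is not rotation invariant.

For $\nu^-$, take points of differentiability $h_n\uparrow h_c$ and a weak limit
point of the corresponding measures $\nu$. These are invariant under all lattice
symmetries, and their densities $p'(h_n)$ converge to $p'_-(h_c)$.
\end{proof}

\end{document}
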